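\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{subsection}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}
\newcommand{\QQ}{\mathbf{Q}}\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Qp}{{\QQ_p}}\newcommand{\Zp}{\ZZ_p}\newcommand{\Cp}{\mathbf{C}_p}
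\newcommand{\dR}{\mathrm{dR}}\newcommand{\DdR}{\mathbf{D}_{\dR}}
\newcommand{\Hf}{H^1_{\mathrm{f}}}\newcommand{\tH}{\widetilde{H}}
\newcommand{\tq}{\tilde{q}}\newcommand{\BB}{\mathbb{B}}\newcommand{\TT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cH}{\mathcal{H}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cN}{\mathcal{N}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cW}{\mathcal{W}}\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bc}{\mathbf{c}}\newcommand{\be}{\mathbf{e}}
\newcommand{\bm}{\mathbf{m}}\newcommand{\bz}{\mathbf{z}}
\newcommand{\htimes}{\mathbin{\hat\otimes}}
\newcommand{\stbt}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Rankin--Eisenstein classes of arbitrary slope and the Bloch--Kato conjecture}
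\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Rankin--Eisenstein classes at critical twists of the convolution of two newforms of different weights, with no condition on either form at $p$, and compute their dual exponentials. We deduce that the Bloch--Kato Selmer group vanishes whenever the critical $L$-value is non-zero, for every such pair of forms and every prime $p$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p$ be any prime, and let $f,g$ be cuspidal newforms of weights $k+2>k'+2\ge1$, of arbitrary levels and characters, with $p$-adic Galois representations $M(f)$ and $M(g)$. The critical values of their Rankin--Selberg $L$-function are the $L(f,g,1+j)$ with $k'+1\le j\le k$. When such a value is non-zero, Bloch and Kato \cite{BK} predict that the Selmer group of $M(f)\otimes M(g)(1+j)$ is zero.

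Kings, Loeffler and Zerbes \cite{KLZ} proved cases of this for ordinary forms, building on \cite{BDR,LLZ}. Loeffler and Zerbes \cite[Theorem C]{LZ} treated non-ordinary forms by interpolating Rankin--Eisenstein classes in Coleman families. They assume that $p$ is odd and prime to the levels, that both forms are $p$-regular, that certain $p$-stabilisations are non-critical, and that the Euler factor at $p$ has no zero at $j$ or $1+j$. They also need a big image hypothesis and, at one twist, a condition on the characters. Recently Burungale and Sangiovanni Vincentelli \cite{BSV} allowed $f$ to have any type at $p$. In their work $g$ is a theta series of an imaginary quadratic field in which the odd prime $p$ splits, and $j$ is an end of the critical range.

In this paper we remove all of these hypotheses. A form which is supercuspidal at $p$ lies in no Coleman family, so we use instead certain vectors in completed cohomology, which we call \emph{test vectors}. They have $q$-expansions with coefficients in $\DdR(M(g)^*)$. By duality it suffices to treat the case $\lambda:=2j-k-k'\ge1$. We put $W=M(f)^*\otimes M(g)^*(-j)$.

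\begin{lettertheorem}
Let $g'$ be a $p$-depleted form in the automorphic representation of $g$, and let $0\ne\delta\in\DdR(M(g))$. There is a test vector $\phi$ whose $q$-expansion, paired with $\delta$, is $g'$. It gives rise to classes in $H^1(\QQ,W)$ which satisfy the Euler system norm relation from $\QQ(\mu_\ell)$, modulo $\ell-1$, for almost all primes $\ell$.
\end{lettertheorem}

The precise statements are Theorem \ref{thm:exist} and Proposition \ref{prop:norm}. The classes depend on a Schwartz function $\Phi$, which also defines an Eisenstein series $E_\Phi$ of weight $\lambda$.

\begin{lettertheorem}[Theorems \ref{thm:erl} and \ref{thm:span}]
For suitable $g'$ and $\Phi$, the dual exponential of the class attached to $(\phi,\Phi)$, paired with $\delta$, is a non-zero multiple of the projection to $M(f)^*$ of the Rankin--Cohen bracket $[g',E_\Phi]_{k-j}$. If $L(f,g,1+j)\ne0$, these dual exponentials span $\Fil^0\DdR(W)$.
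\end{lettertheorem}

Our main result follows from these.

\begin{lettertheorem}[Theorem \ref{thm:BK}]
Let $f,g$ be any cuspidal newforms of weights $k+2>k'+2\ge1$, let $k'+1\le j\le k$, and let $p$ be any prime. If $L(f,g,1+j)\ne0$, then
\[ \Hf\big(\QQ,M(f)\otimes M(g)(1+j)\big)=\Hf\big(\QQ,M(f)^*\otimes M(g)^*(-j)\big)=0. \]
In particular, both groups vanish at every non-central critical point.
\end{lettertheorem}

For example, let $A/\QQ$ be any elliptic curve and $\rho$ any odd irreducible 2-dimensional Artin representation with $L(A,\rho,1)\ne0$. Then the $\rho$-part of the $p^\infty$-Selmer group of $A$ is finite for every $p$; see Theorem \ref{thm:ell}.

Several of the methods have antecedents. The \v{C}ech classes in \S\ref{sect:exist} follow Pan \cite{Pan1,Pan2} and Howe \cite{Howe}, and our $q$-expansions are a version of the Kirillov model of Colmez and Wang \cite{CW}. Computing a dual exponential near a cusp goes back to Kato \cite{Kato} and Colmez \cite{Colmez}, and is also the method of \cite{BSV}. The norm relation is proved by the multiplicity one method of \cite{LSZ}. To avoid a big image hypothesis we use cup products with tame characters and a commutator argument. This idea appears in work of Xu \cite{Xu}, who credits Fan--Wan and a preprint of OpenAI; we prove the version we need. The new ingredients are the use of test vectors to reach the critical range, the residue computation of \S\ref{sect:erl}, and the construction in weight one.

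\begin{remark*}
All our results are rational. We do not bound the order of any Tate--Shafarevich group, nor show that its $p$-part is trivial for almost all $p$.
\end{remark*}

\section{Completed cohomology and $q$-expansions}

\subsection{Notation and conventions}

We fix an isomorphism $\overline{\QQ}_p\cong\mathbf{C}$, and a finite extension $E/\Qp$ with integers $\cO_E$, which we enlarge when convenient. Spaces of forms and period rings are tacitly tensored over $\Qp$ with $E$. We write $\chi$ for the cyclotomic character. Geometric Frobenius at $\ell$ has trace $a_\ell(f)$ on $M(f)$, so the filtration on $\DdR(M(f))$ jumps at $0$ and $k+1$. By $L(f,g,s)$ we mean the primitive $L$-function; it is non-zero wherever the imprimitive one used in \cite{LZ} is. Set
\[ \lambda=2j-k-k',\qquad \nu=k-j,\qquad \mu=j-k'-1=\nu+\lambda-1. \]
Until \S\ref{sect:final} we assume $\lambda\ge1$, so that $1\le\lambda\le k+1$. We write $V=M(g)$ and $W=M(f)^*\otimes V^*(-j)$. Then $W$ is pure of weight $\lambda-2$.

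Let $Y_K\subset X_K$ be the modular curve over $\QQ$ classifying elliptic curves with a $K$-orbit of bases $(e_1,e_2)$ of the full Tate module. A matrix $\gamma=\stbt abcd$ acts by $\gamma e_1=ae_1+ce_2$ and $\gamma e_2=be_1+de_2$. Put $u(b)=\stbt1b01$ and $K_r=1+p^rM_2(\Zp)$. Usually $K=K(N)K_r$, with $N\ge3$ prime to $p$ and $r\ge2$. Let $H=\Zp e_1\oplus\Zp e_2$, and let $\cP_a$ be the space of homogeneous polynomial functions of degree $a$ on $H$, in coordinates $X,Y$. Cohomology of $Y_K$ means continuous cohomology of fundamental groups.

For each compatible system $(\zeta_m)$ of primitive roots of unity, the Tate curve with the basis $((\zeta_m),(q^{1/m}))$ defines a \emph{standard cusp}. These cusps meet every geometric component. We write $a_n(F)$, for $n\in\QQ$, for the coefficients of a form $F$ at a standard cusp, and $\theta=q\,\frac{d}{dq}$. We use $(\zeta_{p^m})$ to define $t\in\mathbf{B}^+_{\dR}$ and to trivialise Tate twists. Formulae involving $a_n$ hold at all standard cusps, with the same constants and signs.

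Let $\pi_g\subset\varinjlim_KH^0(X_K,\omega^{k'+2})$ be the representation of $\GL_2(\mathbf{A}_f)$ belonging to $g$. A form $g'\in\pi_g$ is \emph{$p$-depleted} if it is fixed by $u(\Zp)$ and killed by $\sum_{b=0}^{p-1}u(b/p)$, these matrices acting at $p$. Then $a_n(g')=0$ unless $n$ is a $p$-adic unit.

\subsection{The modular curve at infinite level}

Let $\tH$ be the completed $H^1$ of the tower $Y_{K(N)K_r,\overline\QQ}$, with coefficients in $E$ \cite{Emerton}. It is an admissible Banach representation of $\GL_2(\Qp)$, with commuting actions of $G_\QQ$ and of the Hecke operators away from $Np$. The Eichler--Shimura relation says that
\begin{equation}\label{eq:ES}
 \sigma+\sigma^\iota=\mathsf{t}(\sigma),\qquad\text{where }\sigma^\iota=\mathsf{d}(\sigma)\sigma^{-1}\quad(\sigma\in G_\QQ).
\end{equation}
Here $\mathsf t$ and $\mathsf d$ take values in the completed Hecke algebra, and $\mathsf d$ is a character determined by the action of the centre. By \cite{BLR}, the eigenspace on which $\mathsf t$ and $\mathsf d$ are the trace and determinant of $V$ is $V\otimes\Pi$, where $\Pi=(\tH\otimes V^*)^{G_\QQ}$.

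We use the following results of Scholze \cite[Theorems III.1.2 and IV.2.1]{Sch15}; see also \cite[\S4]{Pan1}. The tower of the $X_K$ has a perfectoid limit $\cX$ over $\Cp$. The Hodge--Tate map turns $e_1,e_2$ into sections of $\omega$ on $\cX$, defined over $\Qp$ and without common zero. Put $z=e_2/e_1$. For $s_0\ge1$ the sets
\[ U_0=\{|z|\ge p^{s_0}\},\qquad U_1=\{|z|\le p^{s_0}\},\qquad U_{01}=U_0\cap U_1 \]
are preimages of affinoids at finite level, and there is a topological isomorphism
\[ \tH\htimes\Cp=H^1(\cX,\cO)=\cO(U_{01})/(\cO(U_0)+\cO(U_1)). \]
It respects the Hecke operators, $G_\Qp$, and $K_s$ for $s>s_0$. We write $[h]$ for the class of $h\in\cO(U_{01})$. The locus $e_1=0$ is the closure of the multiplicative ordinary locus, so for large $s_0$ the set $U_0$ maps into any given strict neighbourhood of that locus at finite level. At a standard cusp $e_1=0$, and $e_2$ is the canonical differential.

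We also use Faltings' Hodge--Tate decomposition \cite{Faltings}. The de Rham representation $H^1(Y_{K,\overline\QQ},\cP_a)$ has graded pieces $\gr^0=H^1(X_K,\omega^{-a})$ and $\gr^{a+1}=H^0(X_K,\omega^{a+2})$, which are realised as follows.
\begin{enumerate}
\item[(F1)] The \v{C}ech class of a finite-level section $h$ of $\omega^{-a}$ on $U_{01}$ corresponds to the map $\Sym^aH\to\tH\htimes\Cp$, $F\mapsto[hF]$.
\item[(F2)] The projection to $\gr^{a+1}$ is obtained by restricting polynomials to the Hodge--Tate line, which is spanned by $e_1$ on the Tate curve, and then applying the local isomorphism $H^1(\hat\cO(1))\cong\Omega^1$. This isomorphism sends the Kummer class of a unit to its logarithmic differential.
\end{enumerate}

\subsection{A circle around the cusp}\label{sect:circle}

Fix a standard cusp. Let $N_r=Np^r$ and $L=\Qp(\mu_{N_r})$. The Tate curve maps the circle $\TT=\{|q^{1/N_r}|=|p|\}$ over $L$ to $Y_K$. Let $\TT_\infty$ be the perfectoid circle over $\Cp$ obtained by adjoining all $p$-power roots of $q^{1/N_r}$; it maps to $U_0$. If $\cG\supset\cH$ are the fundamental groups of $\TT$ and $\TT_\infty$, then
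\[ \cG/\cH=\cN\rtimes G_L,\qquad\cN=u(p^r\Zp), \]
and $G_L$ acts on $H$ through $\stbt\chi001$. We let this group act on $\tH$ through $K_r\times G_L$.

Put $B=\mathbf{B}^+_{\dR}/t^{k+1}$, and let $\BB$ be the Banach ring of sections of $\BB^+_{\dR}/t^{k+1}$ on the universal pro-finite-\'etale cover of $\TT$. By \cite[Theorem 6.5]{Sch13}, we have $H^i(\cH,\BB)=0$ for $i>0$, and $\BB^{\cH}$ is the completed direct sum of the modules
\[ B_n=B\tq^n,\qquad n\in\tfrac1N\ZZ[1/p],\quad \tq=[q^\flat]. \]
The group $G_L$ fixes $\tq^n$. If $N_rn\in\ZZ$, then $u(b)\in\cN$ acts on $B_n$ as $e^{nbt}$. Otherwise $u(p^r)$ acts, modulo $t$, as a non-trivial $p$-power root of unity.

Each $y\in\tH$ restricts to a homomorphism $\cH\to E$. The pairs $(y,\beta)\in\tH\times\BB/B$ with $(\sigma-1)\beta=y(\sigma)$ for all $\sigma\in\cH$ form an extension of $\tH$ by $\BB^\cH/B$. For $n\ne0$ we push this out to an exact sequence of Banach representations of $\cG/\cH$,
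\[ 0\to B_n\to\cY_n\to\tH\to0. \]
Suppose that $N_rn\in\ZZ$, and let $y\in\tH^{\cN}$ have a lift $\tilde y\in\cY_n$. We define $\cK_n(y)\in\Cp$ by
\[ (u(b)-1)\tilde y\equiv b\,\cK_n(y)\tq^n\pmod{tB_n}, \]
and extend $\cK_n$ linearly and continuously to $\tH^\cN\htimes\Cp$.

\begin{lemma}\label{lem:cech}
Let $h\in\cO(U_{01})$ and $b=p^r$. If $(u(b)-1)h=h_0-h_1$ with $h_i\in\cO(U_i)$, then $\cK_n([h])=\pm a_n(h_0)/b$.
\end{lemma}

\begin{proof}
A class $y\in\tH^\cN\htimes\Cp$ defines an $\hat\cO$-torsor on $\cX$. The action of $u(b)$ lifts to it, uniquely up to global functions, and these are constant on $\TT_\infty$. If $\beta$ is a section over $\TT_\infty$, the $n$-th coefficient of $(u(b)-1)\beta$ is independent of all choices, since $u(b)$ fixes $q^n$. For $y=[h]$, the trivialisation over $U_0$ shows that this coefficient is $\pm a_n(h_0)$. It is therefore linear in $y$, and continuous by the open mapping theorem. For $y\in\tH^\cN$ it is $\pm b\cK_n(y)$ by definition.
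\end{proof}

\subsection{Test vectors}

For $s\ge2$, let $\cM$ be the Fr\'echet space of expressions $F=e_1^{k'}F(z)$, with $F(z)$ an analytic function over $E$ on the open disc $|z|<p^s$. The group $K_s$ acts on $\cM$ through its action on $e_1,e_2$; in particular $u(b)F(z)=F(z+b)$. Thus $\cM$ is a completed dual Verma module, and it contains $\Sym^{k'}H$ if $k'\ge0$.

\begin{definition}
A \emph{test vector} is a continuous $K_s$-equivariant linear map $\phi:\cM\to\Pi$, for some $s$ and $N$.
\end{definition}

\begin{proposition}\label{prop:kappa}
Let $\phi$ be a test vector, $r\ge s$ and $n\ne0$. There are a unique continuous lift $\phi_n:\cM\to\cY_n\otimes V^*$ of $\phi$ and a unique $\kappa_n=\kappa_n(\phi)\in L\otimes\DdR(V^*)$, zero unless $N_rn\in\ZZ$, such that
\begin{equation}\label{eq:kappa}
 u(b)\phi_n(F)-\phi_n(u(b)F)=t^{k'+1}\kappa_n\,\tq^n\int_0^be^{nt(b-z)}F(z)\,dz\qquad(b\in p^r\Zp).
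\end{equation}
The lift $\phi_n$ commutes with $G_L$.
\end{proposition}

\begin{proof}
Continuous lifts exist, since surjections of $\Qp$-Banach spaces split. They form a torsor under $Z=\Hom_{\mathrm{cts}}(\cM,B_n\otimes V^*)$. Let $b=p^r$ and $\gamma=u(b)$. On $\cM$, the operator $\gamma-1$ is the product of $b\frac{d}{dz}$ and an automorphism. So it has a continuous right inverse, and its kernel consists of the constants. It has norm at most $p^{-2}$ on each disc of radius $\ge1$.

If $N_rn\notin\ZZ$, the norm bound shows that $\gamma-1$ is bijective on $Z/tZ$, and hence on $Z$. So there is a unique $\gamma$-invariant lift.

If $N_rn\in\ZZ$, then $\gamma-1$ is injective on $Z/tZ$, and evaluation on constants identifies its cokernel with $\Cp\otimes V^*$. For $F(z)=1$ the integral in \eqref{eq:kappa} is $b$ modulo $t$. By d\'evissage, there are a unique lift and a unique $\kappa\in B\otimes V^*$ satisfying \eqref{eq:kappa} at $\gamma$, with $\kappa$ in place of $t^{k'+1}\kappa_n$.

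Both sides of \eqref{eq:kappa} are continuous cocycles in $b$, so the identity extends to $\cN$. For $\sigma\in G_L$, a change of variable shows that $\sigma\phi_n\sigma^{-1}$ satisfies it with $\chi(\sigma)^{-k'-1}\sigma(\kappa)$ in place of $\kappa$. By uniqueness, $\phi_n$ commutes with $G_L$, and $G_L$ acts on $\kappa$ by $\chi^{k'+1}$. This eigenspace of $B\otimes V^*$ is $t^{k'+1}L\otimes\DdR(V^*)$, because the jumps $-k'-1$ and $0$ of $\DdR(V^*)$ lie in $[-k'-1,k-k'-1]$.
\end{proof}

We call $\sum\kappa_nq^n$ the \emph{$q$-expansion} of $\phi$. The group $\cN$ acts locally unipotently on $B_n\otimes V^*+\phi_n(E[z])$ when $N_rn\in\ZZ$. Writing $\mathfrak u$ for the derivative of this action, \eqref{eq:kappa} gives
\begin{equation}\label{eq:lie}
 \mathfrak u\,\phi_n(F)-\phi_n(dF/dz)=t^{k'+1}\kappa_nF(0)\tq^n\qquad(F\in E[z]).
\end{equation}
In particular $\cK_n(\phi(e_1^{k'}))=t^{k'+1}\kappa_n\bmod t$.

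\section{Existence of test vectors}\label{sect:exist}

\subsection{Statement}

\begin{theorem}\label{thm:exist}
Let $g'\in\pi_g$ be $p$-depleted, of tame level $N$, and let $0\ne\delta\in\DdR(V)$. There is a test vector $\phi$ such that, for all $r\ge s$,
\[ \langle\kappa_n(\phi),\delta\rangle=a_n(g')\qquad(n\ne0). \]
As $g'$ varies in a finite-dimensional $\GL_2(\ZZ/N)$-stable space, $\phi$ depends linearly and equivariantly on $g'$.
\end{theorem}

The last assertion will be clear from the constructions. Choose $r_0$ such that $g'$ is fixed by the matrices congruent to $\stbt1*01$ modulo $p^{r_0}$, and let $X'$ be the modular curve of this level. We write $\cW$ for a small strict neighbourhood of the multiplicative ordinary locus of $X'$.

\subsection{Forms of weight at least two}

Suppose $k'\ge0$. We compute de Rham cohomology with the complex $\theta^{k'+1}:\omega^{-k'}\to\omega^{k'+2}$. In the limit over all levels, the $g$-part of $H^1(Y_{K,\overline\QQ},\cP_{k'})$ is $V\otimes\pi_g$, and the $g$-part of $H^1_{\dR}$ is $\DdR(V)\otimes\pi_g$.

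The operator $U_p$ kills $\DdR(V)\otimes g'$. It is bijective on $H^1_{\dR}(\cW)$, since this space is finite-dimensional and $U_p$ has a right inverse on overconvergent forms \cite{Coleman}. So for each $\delta'\in\DdR(V)$, the class $\delta'\otimes g'$ restricts to zero on $\cW$. The space $H^0_{\dR}(\cW)$ consists of forms with constant $q$-expansions, so it is Eisenstein. Hence $\delta'\otimes g'$ lifts uniquely to a Hecke eigenclass in the relative group $H^1_{\dR}(X',\cW)$.

Project this class to $H^1(X',\cW;\omega^{-k'})$. Choose $s_0$ such that $U_0$ maps into $\cW$, and pull back to a finite level $K$ at which $U_0$ and $U_1$ are defined. We obtain a Hecke eigenvector
\[ h\in H^1(X_K,U_0;\omega^{-k'})=\omega^{-k'}(U_{01})/\omega^{-k'}(U_1), \]
defined over $\Qp$. For large $s$, the elements of $\cM$ are sections of $\omega^{k'}$ on $U_1$, and $F\mapsto[hF]$ is a continuous $K_s$-equivariant map
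\[ \cM\to(V\otimes\Pi\htimes\Cp)^{G_\Qp}=\gr^0\DdR(V)\otimes\Pi. \]
If $\eta$ is a basis of $\gr^0\DdR(V)$, we can therefore write $[hF]=\eta\otimes\phi(F)$ for a test vector $\phi$.

\begin{proof}[Proof of Theorem \ref{thm:exist} for $k'\ge0$]
Suppose first that $\delta\in\Fil^1$, and take $\delta'\notin\Fil^1$. By (F1), the restriction of $\phi$ to $\Sym^{k'}H$ is a non-zero multiple of the embedding $x\mapsto x\otimes g'$ of $V$ in $H^1(Y_{K,\overline\QQ},\cP_{k'})$. By \eqref{eq:lie},
\[ \langle\kappa_n,\delta\rangle=\cK_n\big(t^{-k'-1}\delta\otimes\phi(e_1^{k'})\big). \]
By (F2), this is a fixed non-zero multiple of $a_n(g')$, and we rescale $\phi$.

Now suppose that $\delta\notin\Fil^1$. Let $\eta$ be its image in $\gr^0$, and choose $\delta'\in\Fil^1$ so that $\delta'\otimes g'$ is the class of the form $g'$. Then $h=\pm G$, where $G$ is a section on $\cW$ with $\theta^{k'+1}G=g'$. The map $\phi$ kills $\Sym^{k'}H$, since $GF$ extends over $U_0$ for such $F$. So $\beta_i=\phi_n(z^i)$ lies in $B_n\otimes V^*$ for $0\le i\le k'$. By \eqref{eq:lie},
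\[ nt\beta_0=t^{k'+1}\kappa_n\tq^n,\qquad nt\beta_i=i\beta_{i-1}\ \ (1\le i\le k'),\qquad\mathfrak u\,\phi_n(z^{k'+1})=(k'+1)\beta_{k'}. \]
As $k'+1\le k$, the first two relations show that $\kappa_n\in\Fil^0$ and that $k'!\,\kappa_n\tq^n\equiv n^{k'+1}\beta_{k'}$ modulo $t$. On the other hand,
\[ (u(b)-1)\big(Ge_2^{k'+1}/e_1\big)=G\cdot\big((e_2+be_1)^{k'+1}-e_2^{k'+1}\big)/e_1 \]
is regular on $U_0$ and restricts to $(k'+1)bG$ on $\TT_\infty$. By Lemma \ref{lem:cech} and the third relation, $\langle\beta_{k'},\eta\rangle\equiv\pm a_n(G)\tq^n$ modulo $t$. Thus $\langle\kappa_n,\delta\rangle=\pm a_n(g')/k'!$, and we rescale again.
\end{proof}

\subsection{Weight one forms}

Suppose $k'=-1$, so that $V$ is an Artin representation. The substitute for the primitive $G$ is the fact that $\theta^mg'$ is overconvergent to first order in $m$. (Compare the interpolation of the Gauss--Manin connection in \cite{AI}.)

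\begin{lemma}\label{lem:family}
For $s_0$ and $s$ large, there is an analytic map $m\mapsto\Psi_m$, from a neighbourhood of $0$ in $\Zp$ to $\cO(U_0)^{G_\Qp}$, with the following properties.
\begin{enumerate}[(i)]
\item $\Psi_0=g'/e_2$.
\item $\gamma\Psi_m=(d+b/z)^{-1-2m}\Psi_m$ for $\gamma=\stbt abcd\in K_s$.
\item Modulo $m^2$, $\Psi_m$ is a Hecke eigenvector whose eigenvalues correspond under \eqref{eq:ES} to $V(\chi^m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w=4(p-1)$, and let $A$ be the level one Eisenstein series of weight $w$ with constant term $1$. By von Staudt--Clausen, $A\equiv1\bmod p$ and $\xi=-\theta A/(wA)\in q\Zp[[q]]$. For integers $m\ge0$ put
\[ G_m=\sum_{a=0}^m a!\binom ma^2\xi^a\,\theta^{m-a}g'. \]
Comparing terms gives the recursion (cf.~\cite[\S5.2]{Zagier})
\[ G_{m+1}=\big(\theta+(1+2m)\xi\big)G_m-m^2(\theta\xi+\xi^2)G_{m-1}. \]
Where $A\ne0$, the operator $\theta+l\xi$ is the connection on $\omega^l$ induced by one on $\omega$, and $\theta\xi+\xi^2$ is a modular form of weight $4$. Take $\cW$ affinoid, with $A$ invertible on it. Then $G_m$ is a section of $\omega^{1+2m}$ on $\cW$, and its norm grows at most exponentially in $m$.

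Consider the weight one forms $G_m^\circ=G_m/A^{2m/w}$ for $m=wp^2i$, $i\ge0$. The polynomial $a!\binom ma^2$ lies in $\Zp[m/p]$, because $v_p(a!)\le2\lceil a/p\rceil$. At each cusp of the multiplicative locus, $g'$ involves only exponents $n\in\Zp^\times$, and $n^{m-a}$ and $A^{-2m/w}$ are power series in $pi$ with integral coefficients. By the $q$-expansion principle, the $l$-th finite difference of $i\mapsto G_m^\circ$ at $i=0$ has norm $O(p^{-l})$ on the multiplicative locus. Its norm on $\cW$ grows at most exponentially in $l$. Since supremum norms on annuli are log-convex in the radius, it has norm $O(p^{-l/2})$ on a smaller strict neighbourhood. By Amice's criterion, $G^\circ_m$ extends there to a locally analytic function of $m$.

The function $A/e_2^w$ is congruent to $1$ modulo $p$ where $e_1=0$. So, for large $s_0$,
\[ \Psi_m=(G_m^\circ/e_2)\,(A/e_2^w)^{2m/w}\in\cO(U_0) \]
is analytic near $m=0$, and it satisfies (i) and (ii).

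For (iii), note that $m^2$ divides $a!\binom ma^2$ when $a\ge1$. So $\Psi_m$ has the same $q$-expansions as $\theta^mg'$ modulo $m^2$, and Hecke relations for a family of overconvergent forms can be checked on $q$-expansions. If $F$ is an eigenform of weight $l$, the eigenvalues of $F/e_2^l$ correspond to $M(F)(l-1)$. The $p$-adic eigenform $\theta^mg'$ has weight $1+2m$ and Galois representation $V(\chi^{-m})$, which gives (iii).
\end{proof}

We define $I:\cM\to\tH\htimes\Cp$ by
\[ I(F)=\tfrac{d}{dm}[\Psi_me_2F]\big|_{m=0}. \]
If $R(z)$ is any Laurent series converging on $|z|=p^{s_0}$, then
\begin{equation}\label{eq:vanish}
 [g'e_1^{-1}R(z)]=0,
\end{equation}
since $g'e_1^{-1}z^i$ extends over $U_1$ for $i\ge0$ and over $U_0$ for $i<0$. In particular $[\Psi_0e_2F]=0$. By (iii), the image of $I$ therefore lies in $V\otimes\Pi\htimes\Cp$. By (ii) and \eqref{eq:vanish},
\[ \gamma I(F)-I(\gamma F)=-2\,[g'\cdot\gamma F\cdot\log(d+b/z)]=0. \]
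The image is also fixed by $G_\Qp$. Hence $I=\delta_1\otimes\phi^{(1)}+\delta_2\otimes\phi^{(2)}$, where $\delta_1,\delta_2$ is any basis of $\DdR(V)$ and the $\phi^{(i)}$ are test vectors.

\begin{lemma}\label{lem:trace}
Let $y=I(e_1^{-1})$. Then $\cK_n(Ty)=\pm\tr(T)\,a_n(g')$ for all $T\in\End(V)$.
\end{lemma}

\begin{proof}
Put $y_m=[\Psi_mz]$, so that $y_m\equiv my\bmod m^2$. The function
\[ (u(b)-1)(\Psi_mz)=\Psi_mz\big((1+b/z)^{-2m}-1\big) \]
is regular on $U_0$. So $y_m$ is fixed by $u(p^s\Zp)$, and Lemma \ref{lem:cech} gives $\cK_n(y_m)=\pm2m\,a_n(\Psi_m)$. The same holds for the Hecke translates of $\Psi_m$. Let $V'=V(\chi^m)\bmod m^2$. By (iii) and the Chebotarev theorem,
\begin{equation}\label{eq:mod3}
 \cK_n(\mathsf t(\sigma)y_m)\equiv\tr(\sigma\,|\,V')\,\cK_n(y_m)\pmod{m^3}\qquad(\sigma\in G_\QQ).
\end{equation}

Let $\cB$ be the Banach space of $K_s$-analytic vectors in $\tH$ on which $\stbt ab01\in K_s$ acts as $a^{-1}$. For $s$ large, (ii) shows that $y_m$ is an analytic function of $m$ with values in $\cB\htimes\Cp$. From its definition, $\cK_n:\cB\to\Cp$ is equivariant for the Galois action of $G_L$.

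The actions of $\sigma$ and $\sigma^\iota$ on $\cB$ are continuous for the operator norm (cf.~\cite[\S5.1]{Pan1}). Indeed, the dual of the unit ball of $\tH$ is finitely generated over $\cO_E[[K_s]]$. An element $\sigma$ near $1$ acts on generators by a matrix congruent to $1$ modulo a high power of the maximal ideal, and such powers act with small norm on analytic functions.

Let $\mathcal R$ be the closure of the image of $E[G_\QQ]$ in $\End(\cB)\times\End(\cB)^{\mathrm{op}}\times\End(V')$ under $\sigma\mapsto(\sigma,\sigma^\iota,\sigma)$. Sen \cite{Sen} attaches to $G_\Qp\to\mathcal R^\times$ a canonical operator $\nabla\in\mathcal R\htimes\Cp$. Explicitly, there are $U\in(\mathcal R\htimes\Cp)^\times$ and $\nabla_0\in\mathcal R\otimes\overline\QQ_p$ with $U^{-1}\cdot\sigma\cdot{}^\sigma U=\exp(\nabla_0\log\chi(\sigma))$ for $\sigma$ in an open subgroup, and $\nabla=U\nabla_0U^{-1}$. Locally analytic vectors in a completed cyclotomic tower are smooth, so $\nabla$ kills invariant vectors and is killed by equivariant functionals. Thus
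\[ \nabla y_m=0,\qquad\cK_n\circ\nabla=0. \]
Moreover $\nabla$ acts on $V'$ as the scalar $m$. Its second component $\nabla^\iota$ equals $\nabla_{\mathsf d}-\nabla$, where $\nabla_{\mathsf d}$ is the Sen operator of $\mathsf d$. The centre of $K_s$ acts on $y_m$ by $a\mapsto a^{-1-2m}$, so $\mathsf d$ acts on $y_m$ as $\chi^{2m}$ on an open subgroup, and $\nabla_{\mathsf d}\,y_m=2m\,y_m$.

By linearity and continuity, \eqref{eq:ES} and \eqref{eq:mod3} extend to $\mathcal R\htimes\Cp$. Applying them to $\sigma\nabla$, we find
\[ 2m\,\cK_n(\sigma^\iota y_m)=\cK_n\big((\sigma\nabla+\nabla^\iota\sigma^\iota)y_m\big)\equiv m\tr(\sigma\,|\,V)\,\cK_n(y_m)\pmod{m^3}. \]
The coefficient of $m^2$ gives $\cK_n(\sigma^\iota y)=\pm\tr(\sigma\,|\,V)\,a_n(g')$. On $V$, the operator $\sigma^\iota$ has the same trace as $\sigma$, and these operators span $\End(V)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist} for $k'=-1$]
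By \eqref{eq:lie} we have $\cK_n(Ty)=\sum_i\langle\kappa_n(\phi^{(i)}),T\delta_i\rangle$. So Lemma \ref{lem:trace} says that $\kappa_n(\phi^{(i)})=\pm a_n(g')\delta_i^*$, where $\delta_1^*,\delta_2^*$ is the dual basis. Take $\delta_1=\delta$ and $\phi=\pm\phi^{(1)}$.
\end{proof}

\section{Rankin--Eisenstein classes at critical twists}

\subsection{Eisenstein measures}

We use a variant of Kato's Siegel units \cite[\S1]{Kato}. The usual smoothing factor vanishes when $\lambda=2$ and the characters of $f$ and $g$ are inverse to each other, and the variant avoids this.

Fix a prime $\ell_0\ne p$ and an integer-valued Schwartz function $\Phi_0$ on $\QQ_{\ell_0}^2$ with $\int\Phi_0=0$. Choose a lattice $\Lambda_0=\ell_0^e\ZZ_{\ell_0}^2$ under which $\Phi_0$ is invariant, and $a\ge1$ such that $\ell_0^a$ kills its support modulo $\Lambda_0$. Scaling $\Phi_0$, we assume that its values are divisible by $\ell_0^a$. Put $c=1+\ell_0^a$.

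For a lattice $\Lambda=\Lambda_0\times\Lambda'\subset\mathbf A_f^2$, consider the curve isogenous to the universal elliptic curve whose Tate module is $\Lambda$. Its torsion subgroup is $\mathbf A_f^2/\Lambda$. Locally on the base, $\sum_x\Phi_0(x)(-x)$ is the divisor of a function $F$. The function $\vartheta=F^{c^2}/[c]_*F$ is independent of $F$, and is compatible with norms along isogenies of degree prime to $\ell_0$. Hence
\[ \Phi_0\otimes\mathbf 1_{P+\Lambda'}\longmapsto\vartheta(P)\qquad(P\notin\Lambda') \]
extends to an additive map $\Phi\mapsto\mathsf u_\Phi$ with values in modular units. It is defined for $\Phi=\Phi_0\otimes\Phi'$ with $\Phi'$ integer-valued and $\Phi'(0)=0$, and it is equivariant for $\GL_2$ away from $\ell_0$.

Write $\hat\Phi(\xi,y)=\int_{\mathbf A_f}\Phi(x,y)\psi(\xi x)\,dx$, where $\psi$ is the character of $\mathbf A_f/\hat\ZZ$ with $\psi(1/m)=\zeta_m$. The product formula for theta functions on the Tate curve gives
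\begin{equation}\label{eq:dlog}
 \theta\log\mathsf u_\Phi=\text{const}-(c^2-1)\sum_{\xi,y\in\QQ_{>0}}y\big(\hat\Phi(\xi,y)+\hat\Phi(-\xi,-y)\big)q^{\xi y}.
\end{equation}
Let $E_\Phi$ be the Eisenstein series $\sum_{(x,y)\in\QQ^2}\Phi(x,y)(x+y\tau)^{-\lambda}$, defined by Hecke summation if $\lambda\le2$ and normalised so that
\begin{equation}\label{eq:eis}
 E_\Phi=\text{const}+\sum_{\xi,y\in\QQ_{>0}}\xi^{\lambda-1}\big(\hat\Phi(\xi,y)+(-1)^\lambda\hat\Phi(-\xi,-y)\big)q^{\xi y}.
\end{equation}
It is holomorphic, even for $\lambda=2$, since $\int\Phi=0$ \cite[\S3]{Kato}.

Let $\cD=e_1+p^sH$. Suppose that $\Phi$ is a pure tensor fixed by $K$, with $\Phi_p$ supported in $\cD$. The units $\mathsf u_{\mathbf 1_Z\Phi}$, for $Z\subset\cD$ compact open, form an equivariant distribution on $\cD$. As in \cite{Colmez}, Kummer theory turns this into a class
\[ \be_\Phi\in H^1\big(Y_K,\operatorname{Meas}(\cD,\Zp(1))\big). \]

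\subsection{The classes}

For $P=xe_1+ye_2\in\cD$ put
\[ \bm(P)=(xY-yX)^\nu\,(x+yz)^{k'-j}\,(X+Yz)^j\,e_1^{k'}\in\cP_k\otimes\cM. \]
This is the Clebsch--Gordan element, continued to the negative exponent $k'-j$; it plays the part of the overconvergent projector of \cite[\S5]{LZ}. It is homogeneous of degree $-\lambda$ in $P$, and $K_s$ acts on it by $\det^{-\nu}$. Let $\cC$ be the Banach space of continuous maps $\cD\to\cP_k$ which are homogeneous of degree $-\lambda$ under $1+p^s\Zp$.

\begin{lemma}
Let $\phi$ be a test vector fixed by the tame part of $K$, with $r\ge s$. There is a unique class $\bc_\phi\in H^1(Y_K,\cC\otimes V^*(\nu))$ whose restriction to the geometric tower at $p$ is $\phi\circ\bm$.
\end{lemma}

\begin{proof}
By inflation--restriction, it suffices to show that $K_r\cap\operatorname{SL}_2$ has no cohomology in $\cC$. The module $\cC$ is a finite sum of modules induced from open subgroups of Borel subgroups. By Shapiro's lemma and Lazard's theorem, we are reduced to the cohomology of a Borel subalgebra in $\cP_k$ twisted by the weight $\lambda$. The nilradical has cohomology of weights $k+\lambda$ and $-k-2+\lambda$. Neither is zero, as $1\le\lambda\le k+1$.
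\end{proof}

Integration over $\cD$ gives a class $\bc_\phi\cup\be_\Phi\in H^2(Y_K,\cP_k\otimes V^*(\nu+1))$. As $Y_K$ is affine, this maps to a class
\[ \bz_K(\phi,\Phi)\in H^1\big(\QQ,\,H^1(Y_{K,\overline\QQ},\cP_k)(k+1)\otimes V^*(-j)\big). \]
The $G_\QQ$-equivariant maps $\alpha:M(f)\to H^1_c(Y_{K,\overline\QQ},\cP_k)$, for varying $K$, form a model of $\pi_f$. By Poincar\'e duality, each gives a map $H^1(Y_{K,\overline\QQ},\cP_k)(k+1)\to M(f)^*$.

\begin{definition}
We write $\bz_K(\alpha,\phi,\Phi)\in H^1(\QQ,W)$ for the image of $\bz_K(\phi,\Phi)$ under this map.
\end{definition}

The construction applies to any small enough tame level, and $\vol(K)\,\bz_K(\alpha,\phi,\Phi)$ is independent of $K$.

\section{The explicit reciprocity law}\label{sect:erl}

\subsection{The dual exponential}

Since $k'+1\le j\le k$, the dual exponential of $\bz_K(\phi,\Phi)$ lies in $H^0(X_K,\omega^{k+2})\otimes\DdR(V^*)$. We normalise the Rankin--Cohen bracket, which has weight $k+2$, by
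\[ [g',E_\Phi]_\nu=\sum_{a+b=\nu}\frac{(-1)^a\,\theta^ag'\cdot\theta^bE_\Phi}{a!\,b!\,(k'+1+a)!\,(\lambda-1+b)!}. \]

\begin{theorem}[Explicit reciprocity law]\label{thm:erl}
Let $g',\delta,\phi$ be as in Theorem \ref{thm:exist}. Suppose that the sum of the translates of $g'$ under $u(\ZZ/N)\subset\GL_2(\ZZ/N)$ is zero, and that the support $\cD'\subset\cD$ of $\Phi_p$ does not meet the line $y=0$. Then
\[ \big\langle\exp^*\bz_K(\phi,\Phi),\delta\big\rangle=C\,[g',E_\Phi]_\nu \]
for a non-zero constant $C$.
\end{theorem}

\begin{proof}
We work on the circle of \S\ref{sect:circle}. Fix $n\ne0$ with $N_rn\in\ZZ$.

\emph{Step 1: the $n$-th coefficient of the dual exponential.} The map
\[ \mathsf w_n:\cP_k\to B_{-n}(-k),\qquad X^iY^{k-i}\mapsto\tfrac{i!}{k!}(nt)^{k-i}\tq^{-n}, \]
is $\cG$-equivariant, because $\mathfrak u$ acts as $-Y\partial/\partial X$ on the left and as $-nt$ on the right. Modulo $t$, it is $q^{-n}$ times evaluation at $e_1$. Restricting to $\cG$, applying $\mathsf w_n$, and taking the component in $B_0$, we obtain a map
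\[ \mathsf a_n:H^2\big(Y_K,\cP_k\otimes V^*(\nu+1)\big)\to H^2\big(\cN\rtimes G_L,B\otimes V^*(1-j)\big)\to H^1\big(G_L,B\otimes V^*(-j)\big). \]
The second arrow uses $H^1(\cN,B(1))=B$.

The same recipe gives a $G_L$-equivariant map $H^1(Y_{K,\overline\QQ},\cP_k)(k+1)\otimes\mathbf B^+_{\dR}\to B$. It sends a form $F\in\Fil^0\DdR$ to an element of $B^{G_L}=L$. This element can be computed modulo $t$, so it is $\pm a_n(F)$ by (F2).

Now the image of a class $\bz$ in cohomology with $\mathbf B^+_{\dR}$-coefficients is $\log\chi\cup\exp^*\bz$ \cite[Ch.~II, \S1]{KatoLect}. Hence
\begin{equation}\label{eq:step1}
 \mathsf a_n(\bc_\phi\cup\be_\Phi)=\pm\log\chi\cup t^ja_n\big(\exp^*\bz_K(\phi,\Phi)\big).
\end{equation}
The map $x\mapsto\log\chi\cup t^jx$ is an isomorphism from $L\otimes\DdR(V^*)$ to the target of $\mathsf a_n$, since both jumps of $\DdR(V^*)$ lie in $[-j,k-j]$.

\emph{Step 2: the Fourier expansion of $\bc_\phi$.} Choose a continuous linear map $\beta:\cM\to\BB\otimes V^*$ whose coboundary on $\cH$ is $\phi$. Then $\bc'=\bc_\phi-d(\beta\circ\bm)$ is a cocycle of $\cG/\cH$ with coefficients in $\BB^\cH$. It is the uniformly convergent sum of its components $\bc'_m$, for $m\in\frac1N\ZZ[1/p]$. By the open mapping theorem, $\mathsf a_n$ is continuous on cocycles of $\cG$, so we may treat these components separately.

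An element of $u(\ZZ/N)$ acts on $\TT_\infty$, commuting with $\cN\rtimes G_L$, by multiplying each $\tq^m$ by a root of unity, and it acts trivially on $B_0$. So the class of $\bc'_0$ does not change when $\phi$ is translated by this element. The sum of these translates is zero, so $\bc'_0$ is a coboundary.

For $m\ne0$, the cocycle $-\bc'_m$ is cohomologous to $d\phi_m\circ\bm$. By Proposition \ref{prop:kappa}, the latter vanishes on $G_L$, and its value at $u(b)$ is
\begin{equation}\label{eq:cocycle}
 P\longmapsto t^{k'+1}\kappa_m\tq^m\int_{-b}^0e^{-mtz}\,\bm(P)(z)\,dz.
\end{equation}
In particular only the $m$ with $N_rm\in\ZZ$ contribute.

\emph{Step 3: a residue.} Let $P\in\cD'$ and $z_0=-x/y$. As $t$ is nilpotent, the integrand in \eqref{eq:cocycle} is a Laurent polynomial in $z-z_0$. Let $\Xi_P(z)$ be its termwise primitive, using a fixed branch of $\log(z-z_0)$. Then $P\mapsto t^{k'+1}\kappa_m\tq^m\,\Xi_P(0)$ is a continuous function on $\cD'$.

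The element $u(b)$ acts on this function by translating the variable $z$, and replaces $\Xi_P(0)$ by $\Xi_P(-b)$. An element $\sigma\in G_L$ acts by rescaling $z$. It fixes each term except the logarithmic one, in which $\log(x/y)$ changes by $-\log\chi(\sigma)$. Adding the coboundary of the function to \eqref{eq:cocycle}, we find that $\bc'_m$ is cohomologous on $\cD'$ to $\log\chi\cdot\varrho_m$. Here $\varrho_m$ is the $\cG$-invariant function
\[ \varrho_m(P)=t^{k'+1}\kappa_m\tq^m\Res_{z=z_0}\big(e^{-mtz}\,\bm(P)(z)\big). \]

Put $m'=n-m$. The function $\mathsf w_n(\varrho_m)$ is $y^{-\lambda}\tq^{-m'}$ times a polynomial in $x/y$. Invariance under $\cN$ forces this polynomial to be a multiple of $e^{-m'tx/y}$. We find the multiple by putting $x=0$ and $y=1$, so that $\bm=(-X)^\nu z^{-\mu-1}(X+Yz)^j$. The result is
\begin{equation}\label{eq:step3}
 \mathsf w_n(\varrho_m)=\frac{(-1)^\nu}{k!}R(m,m')\,t^j\kappa_m\cdot y^{-\lambda}\tq^{-m'}e^{-m'tx/y},
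\end{equation}
where
\[ R(m,m')=\sum_{a+b=\mu}\frac{(-m)^a}{a!}\binom jb(k-b)!\,(m+m')^b. \]
For $a+b=\mu$, the coefficient of $(-m)^am'^b$ in $R$ is
\[ \frac{j!}{a!\,b!}\sum_{i=0}^a(-1)^i\binom ai\frac{(k-b-i)!}{(j-b-i)!}. \]
The sum is the $a$-th finite difference of a falling factorial of degree $\nu$. It is zero for $a>\nu$, and otherwise equals $\frac{\nu!\,(k-\mu)!}{(\nu-a)!\,(k'+1+a)!}$. Therefore
\begin{equation}\label{eq:RC}
 R(m,m')=j!\,\nu!\,(k-\mu)!\;m'^{\,\lambda-1}\sum_{a+b=\nu}\frac{(-m)^a\,m'^b}{a!\,b!\,(k'+1+a)!\,(\lambda-1+b)!}.
\end{equation}

\emph{Step 4: the Eisenstein measure.} Integrating the invariant function $y^{-\lambda}\tq^{-m'}e^{-m'tx/y}$ against $\be_\Phi$ gives a class in $H^1(\cG,\BB(1))$. Its component in $B_0$ restricts to an element
\[ \epsilon_{m'}\in H^1(\cN,B(1))^{G_L}=L, \]
which we may compute modulo $t$. Approximate $y^{-\lambda}$ uniformly on $\cD'$ by locally constant functions of $y$, and apply (F2) and \eqref{eq:dlog} to the resulting units. Comparison with \eqref{eq:eis} gives
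\[ \epsilon_{m'}=\pm(c^2-1)\,m'^{\,1-\lambda}\,a_{m'}(E_\Phi)\qquad(m'\ne0). \]

\emph{Step 5: conclusion.} By \eqref{eq:step1} and \eqref{eq:step3},
\[ a_n\big(\exp^*\bz_K(\phi,\Phi)\big)=\pm\frac1{k!}\sum_{m+m'=n,\ m\ne0}R(m,m')\,\kappa_m\,\epsilon_{m'}. \]
We pair this with $\delta$, and use Theorem \ref{thm:exist} and \eqref{eq:RC}. If $\lambda\ge2$, then $R(m,0)=0$, and $a_0(E_\Phi)=0$ because $\Phi(x,0)=0$. So the two sides of the theorem have the same non-constant coefficients, with $C=\pm(c^2-1)j!\,\nu!\,(k-\mu)!/k!$, and they are equal.

If $\lambda=1$, their difference on each component is a constant plus a multiple of $\theta^\nu g'$. But $\theta^\nu g'$ is quasimodular of weight $k+1$, and quasimodular forms of distinct weights are linearly independent. So the difference is again zero.
\end{proof}

\subsection{Relation to $L$-values}\label{sect:zeta}

Let $\eta_f$ span $\gr^0\DdR(M(f))$. The space $\Fil^0\DdR(W)$ is dual to $\eta_f\otimes\DdR(V)$. In the setting of Theorem \ref{thm:erl}, the pairing of $\exp^*\bz_K(\alpha,\phi,\Phi)$ with $\eta_f\otimes\delta$ is a non-zero multiple of the Serre duality pairing of $\alpha(\eta_f)$ with $[g',E_\Phi]_\nu$. Over $\mathbf C$, this is a Petersson product against a form in $\pi_{\bar f}$. The bracket is a non-zero multiple of the holomorphic projection of $g'$ times the $\nu$-th Maass--Shimura derivative of $E_\Phi$.

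For pure tensors unramified outside a finite set $S$, the Rankin--Selberg method \cite{Jacquet} therefore gives
\begin{equation}\label{eq:RS}
 \big\langle\exp^*\bz_K(\alpha,\phi,\Phi),\eta_f\otimes\delta\big\rangle=C'\,L^S(f,g,1+j)\prod_{v\in S,\ v<\infty}Z_v(\alpha_v,g'_v,\Phi_v),\qquad C'\ne0.
\end{equation}
Here the $Z_v$ are the local zeta integrals at the point $\lambda/2$, in the unitary normalisation. The local representations are tempered and $\lambda/2>0$, so the following facts hold \cite[\S2]{JPSS}.
\begin{enumerate}
\item[(Z1)] The integral $Z_v$ converges and is not identically zero, and the local $L$-factor $L_v$ is finite. On normalised spherical data, $Z_v=\vol(\GL_2(\ZZ_v))L_v$.
\item[(Z2)] Let $\Phi_v$ be the characteristic function of a non-empty compact open set close enough to $e_1$. Then $Z_v$ is a non-zero multiple of the integral over $\QQ_v^\times$ of the product of the Kirillov functions of $\alpha_v$ and $g'_v$ against a fixed character. This holds in particular for the set $e_1+v^2\ZZ_v^2$ if its stabiliser $J$ fixes both vectors, and the multiple is then $\vol(J)$.
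\item[(Z3)] If both representations are unramified, $Z_v$ spans the space of trilinear forms with its equivariance under $\GL_2(\QQ_v)$. (The exceptional parameters in the proof of uniqueness come from the Jacquet modules and from $\Phi_v(0)$, and they have real part $0$.)
\end{enumerate}

\begin{theorem}\label{thm:span}
If $L(f,g,1+j)\ne0$, the dual exponentials of the classes $\bz_K(\alpha,\phi,\Phi)$ span $\Fil^0\DdR(W)$.
\end{theorem}

\begin{proof}
It suffices to make \eqref{eq:RS} non-zero for any given $\delta\ne0$. By (Z1), $L^S(f,g,1+j)\ne0$ for every $S$.

Suppose that $Z_v$ vanishes whenever $\int\Phi_v=0$. Then it factors through $\int\Phi_v$, and identifies $\pi_{g,v}$ with the twist of $\pi_{f,v}^\vee$ by a power of $|\det|$ independent of $v$. As $k\ne k'$, strong multiplicity one shows that this fails for some good prime $\ell_0\ne p$. At $\ell_0$ we choose data with $\int\Phi_0=0$ and $Z_{\ell_0}\ne0$.

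Choose another prime $\ell_1\ne p$, and take $g'_{\ell_1}\ne0$ with Kirillov function supported on $\ell_1^{-1}\ZZ_{\ell_1}^\times$. Take $g'_p\ne0$ with Kirillov function supported on $\Zp^\times$. At the remaining bad primes, take any non-zero compactly supported Kirillov functions. Then $g'$ satisfies the hypotheses of Theorem \ref{thm:erl}, and Theorem \ref{thm:exist} provides $\phi$ and $s$. At each of these primes, (Z2) gives $\alpha_v$ and $\Phi_v$ with $Z_v\ne0$. At $p$, we may take the support of $\Phi_p$ to be a small ball in $\cD$ missing the line $y=0$.
\end{proof}

\section{Bounding Selmer groups}

\subsection{Norm relations}

For $\sigma\in G_\QQ$ put $P(\sigma)=\det(1-\sigma^{-1}\,|\,W^*(1))$. If $\sigma_\ell$ is an arithmetic Frobenius at a good prime, then $P_\ell=P(\sigma_\ell)$ is the inverse of the local factor of $L(f,g,1+j)$. The representation $W$ is semisimple, being a tensor product of irreducible ones. We enlarge $E$ so that its irreducible summands are absolutely irreducible.

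\begin{lemma}\label{lem:W}
\mbox{}
\begin{enumerate}[(i)]
\item If $W_0$ is an irreducible summand of $W$, then $\Fil^0\DdR(W_0)\ne0$, and neither $W_0$ nor $W_0^*(1)$ has finite image.
\item There is a $\tau\in G_\QQ$ with $\chi(\tau)=1$ and $P(\tau)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By purity of $\det W_0$, the average of the jumps of $\DdR(W_0)$ is $(\lambda-2)/2>-1$. So some jump is $\ge0$. The weight of $W_0^*(1)$ is $-\lambda\ne0$. If $W_0$ had finite image, then $\lambda=2$, and one of the jumps $j-k-k'-2$, $j-k-1$, $j-k'-1$, $j$ of $\DdR(W)$ would be zero. This forces $j=k'+1$, and then $k=k'$. This proves (i).

For $\tau\in G_{\QQ^{\mathrm{ab}}}$ we have $P(\tau)=\big(\tr(\tau|M(f))-\tr(\tau|M(g))\big)^2$. If this were always zero, then $\Hom_{G_{\QQ^{\mathrm{ab}}}}(M(f),M(g))$ would be non-zero. An eigenvector for $\Gal(\QQ^{\mathrm{ab}}/\QQ)$ in this space would make $M(g)$ a twist of $M(f)$, contrary to $k\ne k'$.
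\end{proof}

Fix a class $\bz=\bz_K(\alpha,\phi,\Phi)$. Let $S$ be a finite set of places containing $p$, $\infty$ and all primes at which the data are ramified. Let $G_S$ be the Galois group of the maximal extension of $\QQ$ unramified outside $S$.

\begin{proposition}\label{prop:norm}
After multiplying $\bz$ by a non-zero constant, there is a stable lattice $T\subset W$ such that $\bz\in H^1(G_S,T)$ and, for all $\ell\notin S$,
\[ P_\ell\,\bz\in\operatorname{cores}H^1\big(\ZZ[\mu_\ell,1/S\ell],T\big)+(\ell-1)H^1\big(\ZZ[1/S\ell],T\big). \]
\end{proposition}

\begin{proof}
The $\GL_2(\QQ_\ell)$-translates of $\phi$ span a model of $\pi_{g,\ell}$, since $\phi$ is a spherical eigenvector whose principal series is irreducible. Every ingredient of our construction is functorial for isogenies of $\ell$-power degree, up to powers of the degree. So $\vol(K)\bz_K$ is a trilinear map in the data at $\ell$, which transforms under $\GL_2(\QQ_\ell)$ by a power of $|\det|$. This power can be read off from the centre. It is the same as for $Z_\ell$, because $\be_\Phi$, as a functional on $\cC$, has the same homogeneity as $E_\Phi$ under dilations of $\Phi$. By (Z3), the trilinear map is $Z_\ell$ times a fixed class.

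We now display only the level and the data at $\ell$. Let $\Phi^1$ be the characteristic function of $e_1+\ell^2\ZZ_\ell^2$, let $J$ be its stabiliser, and let $J'\subset J$ be the subgroup where $\det\equiv1\bmod\ell$. The vector $\alpha'=\alpha-\ell^{-1}\sum_{b=0}^{\ell-1}u(b/\ell)\alpha$ is fixed by $J$ and has Kirillov function $\mathbf 1_{\ZZ_\ell^\times}$. So (Z1) and (Z2) give $\bz_J(\alpha',\phi,\Phi^1)=P_\ell\,\bz$.

The vector $u(1/\ell)\alpha$ is fixed by $J'$, and its trace to level $J$ is $\sum_{b=1}^{\ell-1}u(b/\ell)\alpha=(\ell-1)\alpha-\ell\alpha'$. Hence
\[ \bz_{J'}\big(u(1/\ell)\alpha,\phi,\Phi^1\big)=(\ell-1)\,\bz_J(\alpha,\phi,\Phi^1)-\ell P_\ell\,\bz. \]
The left side is a corestriction from $\QQ(\mu_\ell)$, since this field is contained in the constant field of the curve of level $J'$.

Pullbacks, cup products, traces and $\ell$-isogenies preserve integral cohomology. So all three classes, and the class over $\QQ(\mu_\ell)$, have coefficients in a lattice $T$ independent of $\ell$. The identity holds integrally after multiplying by the order of $H^0(\QQ,W/T)$, which is finite by Lemma \ref{lem:W}. Finally, the classes are unramified outside $S$, since $W(-1)$ has weight $\lambda\ne0$ and so has no Frobenius-invariant vectors.
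\end{proof}

\subsection{Locally trivial classes}

The next argument replaces Kolyvagin's derivative construction; compare \cite[Theorem I]{Xu}.

\begin{proposition}\label{prop:strict}
Let $W_0$ be an irreducible summand of $W$, and suppose that $\bz$ has non-zero image in $H^1(\Qp,W_0)$. If $\mathbf b\in H^1(G_S,W_0^*(1))$ is locally trivial at all places of $S$, then $\mathbf b=0$.
\end{proposition}

\begin{proof}
Replace $\bz$ and $T$ by their projections to $W_0$. Represent $\bz$ and $\mathbf b$ by cocycles. After scaling, $\mathbf b$ has values in $T^*(1)$, and $\mathbf b|_{G_{\QQ_v}}=dm_v$ with $m_v\in T^*(1)$ for each $v\in S$. The class of $\bz\cup\mathbf b$ in $H^2(G_S,\cO_E(1))$ is locally trivial, so it is zero by class field theory. Write $\bz\cup\mathbf b=d\epsilon$.

Each $\epsilon_v=\epsilon+\bz\cup m_v$ is a cocycle $G_{\QQ_v}\to\cO_E(1)$. Adding to $\epsilon$ the Kummer cocycle of an element of $\ZZ[1/S]^\times\otimes\cO_E$, we may assume that $\epsilon_v$ has valuation $0$, as a Kummer class, for every finite $v\in S$. On the open set where $P(\sigma)\ne0$, define a continuous function by
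\[ h(\sigma)=\epsilon(\sigma)+\big\langle\bz(\sigma),\,\sigma(\sigma-1)^{-1}\mathbf b(\sigma)\big\rangle. \]

We claim that $h(\sigma)=0$ if $\chi(\sigma)=1$. Choose primes $\ell\notin S$ with Frobenius elements $\sigma_\ell\to\sigma$. Let $p^n$ be the largest power of $p$ dividing $\ell-1$, so that $n\to\infty$. Let $\psi:\Gal(\QQ(\mu_\ell)/\QQ)\to\ZZ/p^n$ be surjective. Cup product with $\psi$ kills corestrictions from $\QQ(\mu_\ell)$. By Proposition \ref{prop:norm}, we therefore have $P_\ell\,\psi\cup\bz=d\beta$ for a cochain $\beta:G_{S\cup\{\ell\}}\to T/p^n$. Then
\[ 2P_\ell\,\big(\beta\cup\mathbf b+P_\ell\,\psi\cup\epsilon\big) \]
is a 2-cocycle with values in $\cO_E/p^n(1)$, and its local invariants sum to zero.

At $v\in S$ it is cohomologous to $2P_\ell^2\,\psi\cup\epsilon_v$. This is trivial at finite $v$, as $\psi$ is unramified there, and at $\infty$, as it is a multiple of $2$. At $\ell$, the element $m_\ell=P_\ell(\sigma_\ell-1)^{-1}\mathbf b(\sigma_\ell)$ is integral and satisfies $dm_\ell=P_\ell\mathbf b$. So the cocycle is cohomologous at $\ell$ to $2P_\ell\,\psi\cup(P_\ell\epsilon+\bz\cup m_\ell)$. The last factor is unramified, with value $P_\ell h(\sigma_\ell)$ at $\sigma_\ell$, while $\psi$ is totally ramified. It follows that $2P_\ell^2h(\sigma_\ell)\equiv0\bmod p^n$. The claim follows in the limit.

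Let $F$ be the field cut out by $M(f)\oplus M(g)\oplus E(1)$. On $G_F$, the cocycles $\bz$ and $\mathbf b$ are homomorphisms. They vanish on the commutator $\sigma$ of any $\sigma_1,\sigma_2\in G_F$. With $\tau$ as in Lemma \ref{lem:W}, the claim and the relation $d\epsilon=\bz\cup\mathbf b$ give
\[ 0=h(\tau\sigma)-h(\tau)=\epsilon(\sigma)=\langle\bz(\sigma_2),\mathbf b(\sigma_1)\rangle-\langle\bz(\sigma_1),\mathbf b(\sigma_2)\rangle. \]
Thus the span $U$ of $(\bz,\mathbf b)(G_F)$ is isotropic for the natural symplectic form on $W_0\oplus W_0^*(1)$. In particular it is a proper $G_\QQ$-submodule.

The Lie algebra of $\Gal(F/\QQ)$ is reductive. It acts semisimply on $W_0$ and $W_0^*(1)$, and by Lemma \ref{lem:W} it has no invariants in either. So $\Gal(F/\QQ)$ has no cohomology in these modules, and restriction to $G_F$ is injective on $H^1$. Suppose that $\mathbf b\ne0$. Then $U$ surjects onto both irreducible factors, so it is the graph of an isomorphism $W_0\cong W_0^*(1)$. This isomorphism carries the class of $\bz$ to that of $\mathbf b$. That is impossible, as only one of them is trivial at $p$.
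\end{proof}

\subsection{The Bloch--Kato Selmer group}\label{sect:final}

We now allow any $j$ with $k'+1\le j\le k$.

\begin{theorem}\label{thm:BK}
If $L(f,g,1+j)\ne0$, then $\Hf(\QQ,W^*(1))=\Hf(\QQ,W)=0$. The hypothesis holds automatically unless $2j=k+k'+1$.
\end{theorem}

\begin{proof}
Replacing $(f,g,j)$ by $(\bar f,\bar g,k+k'+1-j)$ exchanges $W$ with $W^*(1)$, and $\lambda$ with $2-\lambda$. By the functional equation, it preserves the non-vanishing of the $L$-value. So we may assume $\lambda\ge1$. For $\lambda\ge2$ the $L$-value is non-zero, by absolute convergence or by \cite{Shahidi}.

By (Z1) and local--global compatibility \cite{Carayol,Saito}, we have $H^0(\QQ_v,W^*(1))=0$ for all primes $v\ne p$, and $\mathbf D_{\mathrm{cris}}(W^*(1))^{\varphi=1}=0$. Hence $\Hf(\QQ_v,W^*(1))=0$ for $v\ne p$, and $\Hf(\Qp,W^*(1))$ is the image of the exponential map.

Let $\mathbf b\in\Hf(\QQ,W^*(1))$, and write its localisation at $p$ as $\exp(x)$. We first argue as in \cite[\S8.2]{LZ}. Global reciprocity gives $\langle x,\exp^*\bz\rangle=0$ for every $\bz\in H^1(\QQ,W)$. By Theorem \ref{thm:span}, it follows that $x\in\Fil^0$. So $\mathbf b$ is locally trivial everywhere.

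Let $W_0$ be an irreducible summand of $W$. By Theorem \ref{thm:span} and Lemma \ref{lem:W}, one of our classes has non-zero image in $H^1(\Qp,W_0)$. By Proposition \ref{prop:strict}, the component of $\mathbf b$ in $W_0^*(1)$ is zero. Thus $\Hf(\QQ,W^*(1))=0$.

Finally, neither $W$ nor $W^*(1)$ has Galois invariants. So the Poitou--Tate formula \cite[Ch.~II]{FPR} reads
\[ \dim\Hf(\QQ,W)-\dim\Hf(\QQ,W^*(1))=\dim\DdR(W)/\Fil^0-\dim H^0(\mathbf R,W)=2-2=0. \qedhere \]
\end{proof}

\subsection{Application to elliptic curves}

The following result removes all the auxiliary hypotheses from \cite[Theorem 8.4.1]{LZ}.

\begin{theorem}\label{thm:ell}
Let $A/\QQ$ be an elliptic curve, and let $\rho$ be an odd irreducible 2-dimensional Artin representation with splitting field $F$. If $L(A,\rho,1)\ne0$, then for every prime $p$ the $\rho$-isotypic parts of $\operatorname{Sel}_{p^\infty}(A/F)$ and of the $p$-primary Tate--Shafarevich group of $A/F$ are finite.
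\end{theorem}

\begin{proof}
The curve $A$ is modular, and so is $\rho$ \cite{KW}. Apply Theorem \ref{thm:BK} with $k=0$, $k'=-1$ and $j=0$, for each embedding of the coefficient field of $\rho$ in $\overline\QQ_p$. It shows that neither $\rho$ nor its dual occurs in $\Hf(F,V_pA)$. This space is the rational Tate module of $\operatorname{Sel}_{p^\infty}(A/F)$.
\end{proof}

\begin{thebibliography}{KatL}

\bibitem[AI]{AI} F.~Andreatta and A.~Iovita, \emph{Triple product $p$-adic $L$-functions associated to finite slope $p$-adic families of modular forms}, Duke Math. J. \textbf{170} (2021).

\bibitem[BDR]{BDR} M.~Bertolini, H.~Darmon and V.~Rotger, \emph{Beilinson--Flach elements and Euler systems II}, J. Algebraic Geom. \textbf{24} (2015).

\bibitem[BK]{BK} S.~Bloch and K.~Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.

\bibitem[BLR]{BLR} N.~Boston, H.~W. Lenstra and K.~Ribet, \emph{Quotients of group rings arising from two-dimensional representations}, C. R. Acad. Sci. Paris \textbf{312} (1991).

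\bibitem[BSV]{BSV} A.~Burungale and M.~Sangiovanni Vincentelli, \emph{Theta classes on modular curves and Euler systems II: A rank-zero $p$-adic Gross--Zagier formula and applications}, arXiv:2612.04472.

\bibitem[Car]{Carayol} H.~Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986).

\bibitem[Cole]{Coleman} R.~Coleman, \emph{Classical and overconvergent modular forms}, Invent. Math. \textbf{124} (1996); \emph{Classical and overconvergent modular forms of higher level}, J. Th\'eor. Nombres Bordeaux \textbf{9} (1997).

\bibitem[Colm]{Colmez} P.~Colmez, \emph{La conjecture de Birch et Swinnerton-Dyer $p$-adique}, Ast\'erisque \textbf{294} (2004).

\bibitem[CW]{CW} P.~Colmez and S.~Wang, \emph{Une factorisation de la cohomologie compl\'et\'ee et du syst\`eme de Beilinson--Kato}, arXiv:2104.09200.

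\bibitem[Eme]{Emerton} M.~Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. \textbf{164} (2006).

\bibitem[Fal]{Faltings} G.~Faltings, \emph{Hodge--Tate structures and modular forms}, Math. Ann. \textbf{278} (1987).

\bibitem[FPR]{FPR} J.-M. Fontaine and B.~Perrin-Riou, \emph{Autour des conjectures de Bloch et Kato}, Motives, Proc. Sympos. Pure Math. \textbf{55}, 1994.

\bibitem[How]{Howe} S.~Howe, \emph{Overconvergent modular forms are highest weight vectors in the Hodge--Tate weight zero part of completed cohomology}, arXiv:2008.08029.

\bibitem[Jac]{Jacquet} H.~Jacquet, \emph{Automorphic forms on $\GL(2)$, Part II}, Lecture Notes in Math. \textbf{278}, 1972.

\bibitem[JPSS]{JPSS} H.~Jacquet, I.~Piatetski-Shapiro and J.~Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. \textbf{105} (1983).

\bibitem[Kat1]{KatoLect} K.~Kato, \emph{Lectures on the approach to Iwasawa theory for Hasse--Weil $L$-functions via $B_{\dR}$, I}, Lecture Notes in Math. \textbf{1553}, 1993.

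\bibitem[Kat2]{Kato} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004).

\bibitem[KW]{KW} C.~Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture (I)}, Invent. Math. \textbf{178} (2009).

\bibitem[KLZ]{KLZ} G.~Kings, D.~Loeffler and S.~L. Zerbes, \emph{Rankin--Eisenstein classes and explicit reciprocity laws}, Camb. J. Math. \textbf{5} (2017).

\bibitem[LLZ]{LLZ} A.~Lei, D.~Loeffler and S.~L. Zerbes, \emph{Euler systems for Rankin--Selberg convolutions of modular forms}, Ann. of Math. \textbf{180} (2014).

\bibitem[LSZ]{LSZ} D.~Loeffler, C.~Skinner and S.~L. Zerbes, \emph{Euler systems for $\operatorname{GSp}(4)$}, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem[LZ]{LZ} D.~Loeffler and S.~L. Zerbes, \emph{Rankin--Eisenstein classes in Coleman families}, Res. Math. Sci. \textbf{3} (2016).

\bibitem[Pan1]{Pan1} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi \textbf{10} (2022).

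\bibitem[Pan2]{Pan2} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves II}, preprint, 2022.

\bibitem[Sai]{Saito} T.~Saito, \emph{Modular forms and $p$-adic Hodge theory}, Invent. Math. \textbf{129} (1997).

\bibitem[Sch1]{Sch13} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi \textbf{1} (2013).

\bibitem[Sch2]{Sch15} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. \textbf{182} (2015).

\bibitem[Sen]{Sen} S.~Sen, \emph{An infinite dimensional Hodge--Tate theory}, Bull. Soc. Math. France \textbf{121} (1993).

\bibitem[Sha]{Shahidi} F.~Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. \textbf{103} (1981).

\bibitem[Xu]{Xu} R.~Xu, \emph{Higher-rank Euler system arguments without big-image hypotheses}, arXiv:2612.43967.

\bibitem[Zag]{Zagier} D.~Zagier, \emph{Elliptic modular forms and their applications}, The 1-2-3 of modular forms, Springer, 2008.

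\end{thebibliography}
\end{document}
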